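# Maximal Deviation and Exact Sup-norm Risk in Invariant Density Estimation for Planar Diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rates of convergence for estimating the invariant density of a multivariate diffusion have been studied extensively, but they do not calibrate a confidence band or identify the optimal uniform error. This paper solves both problems in the plane. For general elliptic diffusions, reversible or not, the maximal deviation of the kernel estimator converges to a randomly shifted Gumbel law. For densities of smoothness $\beta>1$ and observation time $T$, the standardized minimax sup-norm risk is $T^{-1/2}\{\beta^{-1}\log T-\frac34\log\log T+O(1)\}$. We also give a bootstrap band with asymptotically exact coverage.

## 1. Introduction

Let $X$ be a stationary solution of the stochastic differential equation
$$dX_t=b(X_t)\,dt+\sigma(X_t)\,dW_t \tag{1}$$
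in $\mathbb R^2$, observed on $[0,T]$. Put $a=\sigma\sigma^\top$. The invariant density $f$ is usually estimated by
$$\hat f(x)=\frac1T\int_0^TK_h(X_t-x)\,dt,\qquad K_h=h^{-2}K(\cdot/h). \tag{2}$$
To assess the shape of $f$, or to compare it with a parametric model, one needs the distribution of the largest error of $\hat f$ over a region.

For independent observations, Bickel and Rosenblatt (1973) found a Gumbel limit for this error, and Korostelev and Nussbaum (1999) found the exact minimax constant in sup norm. Liu and Wu (2010) extended the limit theorem to time series. Scalar diffusions have local times, which lead to Donsker theorems (van der Vaart and van Zanten, 2005). Neither theory covers (1). A planar diffusion has no local time, and the correlations of $\hat f$ decay only logarithmically with distance.

For multivariate diffusions, Dalalyan and Reiß (2007) obtained pointwise rates, Rohde and Strauch (2010) proved central limit theorems for smoothed empirical processes, and Strauch (2018) studied the sup-norm risk under reversibility. In the plane, Dexheimer, Strauch and Trottner (2022) bounded the sup-norm risk by $O(\log T/\sqrt T)$ without reversibility. Amorino and Gloter (2021) showed that the minimax pointwise rate is $\sqrt{\log T/T}$. These risk bounds concern orders of magnitude. We know of no limit law for the maximal deviation and no exact constant for the risk.

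We supply both. First, we prove the planar counterpart of the Bickel–Rosenblatt theorem, allowing a non-gradient drift, a variable diffusion matrix and a signed kernel. Second, we determine the minimax risk up to $O(T^{-1/2})$, which is the order of the fluctuations of the loss. The answer contains the iterated-logarithm correction that Bramson (1978) found for branching Brownian motion.

The closest probabilistic work concerns logarithmically correlated fields. We use the tightness theorem of Acosta (2014) and the convergence theorem of Ding, Roy and Zeitouni (2017). The latter treats one-sided maxima of lattice fields whose microscopic covariance structure is the same everywhere. Here that structure varies with $a(x)$, and we need the absolute maximum over a continuum. We bridge the gap by a decomposition into coarse and fine fields, an idea from Bramson, Ding and Zeitouni (2016). Related results for simple random walk and Brownian motion give the first order of extreme local times (Abe, 2015) and limit laws for cover times (Dembo, Rosen and Zeitouni, 2026; Zhou, 2026).

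Section 2 gives the assumptions and Section 3 the main results. Section 4 constructs the confidence band. The proofs are in Sections 5 and 6.

## 2. Model and Assumptions

Write $B_r$ for the open disc of radius $r$ about the origin, and put
$$D=[0,1]^2,\qquad U=B_4,\qquad D_N=\{0,1/N,\dots,(N-1)/N\}^2 .$$
Any rectangle can be mapped to $D$ by an affine change of coordinates. Let $\|g\|_D=\sup_D|g|$, and let $P_t$ be the transition kernel of $X$. We assume the following.

**(a)** The coefficients $a$ and $b$ are locally Hölder continuous, and $a(x)$ is positive definite for every $x$.

**(b)** The process does not explode. Its invariant law $\Pi$ has a positive, locally Hölder continuous density $f$.

**(c)** For some $\kappa>0$ and some locally bounded $V$ with $\Pi(V)<\infty$, we have $\|P_t(x,\cdot)-\Pi\|_{TV}\le V(x)e^{-\kappa t}$.

**(d)** The kernel $K$ is $C^2$, is supported in $B_1$, and has integral one.

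**(e)** For some $\delta_0>0$, the number $\lambda=\log(1/h)$ satisfies $\delta_0\log T\le\lambda\le T^{1/100}$.

Condition (c) is exponential ergodicity. It holds, for example, when $a$ is bounded and $b(x)\cdot x\le-c|x|$ for large $|x|$. Condition (e) admits every polynomial bandwidth, so $Th^2\to\infty$ is not required. The exponent $1/100$ has not been optimized.

We say that a model has *size at most $R$* if $\Pi(V)\le R$, $\kappa\ge1/R$, and the following are at most $R$ on $B_7$: the suprema of $|a^{-1}|$, $1/f$ and $V$, and the $C^\nu$ norms of $a$, $b$ and $f$, where $\nu=1/R$. Every model satisfying (a)–(c) has finite size. Finally, define
$$s(x)^2=\frac{2f(x)}{\pi\sqrt{\det a(x)}},\qquad m(h)=2\log\frac1h-\frac34\log\log\frac1h .$$

## 3. Maximal Deviation and Minimax Estimation

### 3.1. Limit law of the maximal deviation

The standardized error is
$$S_T(x)=\sqrt T\,\{\hat f(x)-\mathbb E\hat f(x)\}/s(x).$$

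**Theorem 3.1.** *Under (a)–(e), there is a random variable $Z\in(0,\infty)$ such that*
$$\mathbb P\big(\|S_T\|_D-m(h)\le z\big)\longrightarrow F(z):=\mathbb E\exp(-Ze^{-2z}),\qquad z\in\mathbb R .$$
*The law of $Z$ depends only on $a$, $b$ and $K$. It is not degenerate, and in fact $\mathbb EZ=\infty$.*

The proof is in Section 5.1. It does not identify the law of $Z$ explicitly, and the band in Section 4 does not require it.

The scale $s$ can be estimated from the quadratic variation of the path. Put
$$\hat A(x)=\frac1T\int_0^TK_h(X_t-x)\,d\langle X\rangle_t,\qquad \hat s(x)^2=\frac{2\hat f(x)^2}{\pi\sqrt{\det\hat A(x)}},$$
with $\hat s(x)=1$ if the last expression is not a positive number. We say that $K$ has *order $\beta$* if its moments of degrees $1,\dots,\lceil\beta\rceil-1$ vanish.

**Corollary 3.2.** *Suppose in addition that $f\in C^\beta(U)$, that $K$ has order $\beta$, and that $\sqrt T h^\beta\to0$. Then $\sqrt T\|(\hat f-f)/\hat s\|_D-m(h)$ converges in law to $F$.*

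### 3.2. The minimax risk

Let $\mathcal P(\beta,R)$ be the set of models that satisfy (a)–(c), have size at most $R$, and obey $\|f\|_{C^\beta(B_7)}\le R$.

**Theorem 3.3.** *Let $\beta>1$. There is $R_0(\beta)$ such that, for every $R\ge R_0(\beta)$,*
$$\inf_{\tilde f}\ \sup_{\mathcal P(\beta,R)}\ \sqrt T\;\mathbb E\Big\|\frac{\tilde f-f}{s}\Big\|_D=\frac{\log T}{\beta}-\frac34\log\log T+O(1).$$
*The infimum is over all estimators. The bound is attained by (2) with $h=T^{-1/(2\beta)}$ and any kernel of order $\beta$ satisfying (d). The lower bound holds even if it is known that $\sigma$ is the identity and $b$ is a gradient.*

The proof is in Section 5.2. Since $s$ is bounded above and below on the class, the unweighted minimax rate is $\log T/\sqrt T$. In contrast with independent sampling, the radius $R$ affects only the remainder.

## 4. Simultaneous Confidence Bands

### 4.1. A multiplier bootstrap

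The limit $F$ depends on the unknown coefficients, so we simulate the critical value. Choose $N$ with $Nh\to\infty$ and $\log N=O(\lambda)$.

- Divide $[0,T]$ into $n=\lfloor T^{3/4}\rfloor$ equal intervals $I_1,\dots,I_n$.
- Draw independent standard normal variables $e_1,\dots,e_n$ and form
$$S^*(x)=\frac1{\sqrt T\,\hat s(x)}\sum_{i=1}^ne_i\int_{I_i}\{K_h(X_t-x)-\hat f(x)\}\,dt .$$
- Let $\hat c_\alpha$ be the $(1-\alpha)$-quantile of $\max_{D_N}|S^*|$ given the data.

**Proposition 4.1.** *Under the conditions of Corollary 3.2, $\hat c_\alpha=m(h)+F^{-1}(1-\alpha)+o_{\mathbb P}(1)$, and*
$$\mathbb P\big(|\hat f(x)-f(x)|\le\hat c_\alpha\hat s(x)/\sqrt T\ \text{ for all }x\in D\big)\to1-\alpha .$$

### 4.2. Choice of bandwidth

Take $h=T^{-1/(2\beta)}/\omega_T$, where $\omega_T\to\infty$ slowly. Then $\hat c_\alpha$ exceeds the minimax value in Theorem 3.3 by $2\log\omega_T+O_{\mathbb P}(1)$. Thus undersmoothing has only an additive cost, which can diverge arbitrarily slowly.

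## 5. Proofs of the Main Results

Unless indicated otherwise, constants $C$ and $c$ depend only on the size of the model, $K$, $\delta_0$ and $\beta$.

### 5.1. Proof of Theorem 3.1

We first show that the long-run covariance has a logarithmic singularity. We then replace $S_T$ by a Gaussian field. Finally, we approximate this field by a smooth field plus independent stationary fields on small squares, and take the limit conditionally on the smooth field.

#### 5.1.1. Known results on Gaussian maxima

Call a continuous centered Gaussian field $\varphi$ on $D$ *$(A,h)$-regular* if
$$\big|\operatorname{Cov}(\varphi(x),\varphi(y))+\log(|x-y|\vee h)\big|\le A, \tag{3}$$
and $\mathbb E(\varphi(x)-\varphi(y))^2\le A|x-y|/h$ whenever $|x-y|\le h$. Call a centered Gaussian field on $D_N$ *$A$-logarithmic* if (3) holds with $h=1/N$. In the next three facts, $h$ is small, $N$ is large, and the constants depend only on $A$.

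**(F1)** (Acosta, 2014, Theorem 1.1.) An $(A,h)$-regular field satisfies $\mathbb P(|\max_D\varphi-m(h)|\ge z)\le Ce^{-cz}$ for $z\ge0$. By bilinear interpolation, the same holds for $A$-logarithmic fields with $h=1/N$.

**(F2)** (Ding, Roy and Zeitouni, 2017, Proposition 1.1 and Lemma 2.2.) For an $A$-logarithmic field, $B\subset D_N$ and $z\in\mathbb R$,
$$\mathbb P\big(\max_B\varphi\ge m(1/N)+z\big)\le C(|B|/N^2)^{1/2}(1\vee z)e^{-2z}.$$
If $B=D_N$ and $1\le z\le\sqrt{\log N}$, this probability is at least $cze^{-2z}$.

Let $\mathcal G$ be the class of distribution functions $\mathbb E\exp(-Ze^{-2z})$ with $0<Z<\infty$. A distribution function belongs to $\mathcal G$ exactly when it is completely monotone as a function of $e^{-2z}$. Hence $\mathcal G$ is closed under shifts, products, mixtures and weak convergence to a probability law.

**(F3)** (Ding, Roy and Zeitouni, 2017, Theorems 1.3 and 1.4.) Let the fields $\varphi_N$ be $A$-logarithmic. Suppose that, for fixed $k,k'\in\mathbb Z^2$ and uniformly in $v$,
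$$\operatorname{Cov}\big(\varphi_N(v+k/N),\varphi_N(v+k'/N)\big)=\log N+u(v)+g(k-k')+o(1),$$
where $u$ is continuous. Suppose also that the covariance converges to a continuous function off the diagonal, uniformly at any positive distance from it. Then $\max\varphi_N-m(1/N)$ converges to a law in $\mathcal G$.

#### 5.1.2. The long-run covariance

**Lemma 5.1.** *On $U$, the measure $P_t(x,\cdot)$ has a density $p_t(x,y)$. It satisfies $p_t(x,y)\le C/t$ for $t\le1$ and all $x$, and $|p_t(x,y)-f(y)|\le Ce^{-\kappa t}$ for $t\ge1$ and $x\in U$. With $G(x,y)=\int_0^\infty\{p_t(x,y)-f(y)\}dt$,*
$$\Gamma(x,y):=\frac{f(x)G(x,y)+f(y)G(y,x)}{s(x)s(y)}=-\log|a(x)^{-1/2}(x-y)|+\Gamma_0(x,y), \tag{4}$$
*where $\Gamma_0$ is continuous on $U\times U$ and $|\Gamma_0|\le C$.*

*Proof.* Extend $a$ and $b$ from $B_6$ to bounded Hölder coefficients with a uniformly elliptic diffusion matrix. Let $\tilde p_t$ be the resulting transition density, and let $\mathfrak n_\Sigma$ be the $N(0,\Sigma)$ density. By the parametrix construction (Friedman, 1964, Chapter 1), $\tilde p_t$ and $\nabla_x\tilde p_t$ are continuous, and for $t\le1$,
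$$\tilde p_t+t^{1/2}|\nabla_x\tilde p_t|+t^{-\nu/2}|\tilde p_t-\mathfrak n_{ta(y)}(x-y)|\le Ct^{-1}e^{-c|x-y|^2/t}.$$
Let $\mathcal L$ be the generator of $X$. Take a smooth $\zeta$ supported in $B_6$ with $\zeta=1$ on $B_5$, and set
$$q_t(x,y)=\tilde p_t(x,y)\,\mathcal L\zeta(x)+\nabla\zeta(x)^\top a(x)\nabla_x\tilde p_t(x,y).$$
For $y\in U$, this vanishes unless $|x-y|\ge1$, so it is bounded for $t\le1$. Apply Itô's formula to $(\zeta\tilde P_{t-r}g)(X_r)$, with $g$ smooth and supported in $U$. This gives
$$p_t(x,y)=\zeta(x)\tilde p_t(x,y)+\mathbb E_x\int_0^tq_{t-r}(X_r,y)\,dr .$$
The last term is $O(t)$. It is continuous in $(x,y)$ because the law of the diffusion depends weakly continuously on its starting point. The first bound follows.

For $t\ge1$, we have $p_t(x,y)-f(y)=\int p_1(w,y)\{P_{t-1}(x,dw)-\Pi(dw)\}$. This gives continuity and, by (c), the second bound.

By dominated convergence, $G(x,y)$ differs on $U\times U$ by a bounded continuous function from $\int_0^1\mathfrak n_{ta(y)}(x-y)dt$. It therefore differs by such a function from
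$$-\frac{\log|a(y)^{-1/2}(x-y)|}{\pi\sqrt{\det a(y)}} .$$
In $\Gamma$, each of the two logarithms has coefficient $-\frac12+O(|x-y|^\nu)$, and the logarithms differ by $O(|x-y|^\nu)$. This proves (4). ∎

The kernel $\Gamma$ is nonnegative definite, since its quadratic form is a long-run variance. Let $\Phi$ be the centered Gaussian process, indexed by bounded functions on $U$, with covariance $\iint g(x)\Gamma(x,y)g'(y)\,dx\,dy$. Define
$$\varphi_h(x)=\Phi(K_h(\cdot-x)).$$

For any Lipschitz $k$ supported in $B_1$ with $\int k=1$, the field $\Phi(k_h(\cdot-x))$ is $(A,h)$-regular, with $A$ independent of $h$. Indeed, (3) follows from $\Gamma(x,y)=-\log|x-y|+O(1)$. For $|x-y|\le h$, the function $k_h(\cdot-x)-k_h(\cdot-y)$ is $O(|x-y|h^{-3})$ and has support of diameter $O(h)$. Its integral is zero, so the term $\log(1/h)$ cancels and its variance is $O(|x-y|^2/h^2)$.

**Lemma 5.2.** *If $Nh\ge1$, then $\mathbb E\big(\|\varphi_h\|_D-\max_{D_N}|\varphi_h|\big)\le C/(Nh)$.*

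*Proof.* By (d), $\varphi_h$ has a $C^1$ version, and the eight fields $\pm\varphi_h\pm2h\partial_i\varphi_h$ are regular. Let $H$ be the largest of their maxima, and let $M=\|\varphi_h\|_D$. Then $\mathbb E(H-M)\le C$ by (F1). Moreover, $h|\nabla\varphi_h|\le H-|\varphi_h|$ on $D$. Apply Gronwall's inequality to $H-|\varphi_h|$ along the segment from a maximizer of $|\varphi_h|$ to the nearest grid point. We obtain
$$M-\max_{D_N}|\varphi_h|\le(H-M)\big(e^{\sqrt2/(Nh)}-1\big).\qquad∎$$

#### 5.1.3. Blocking and Gaussian approximation

Let $\lambda$ satisfy the bounds in (e). Let $\mathcal H$ be a family of at most $e^{C\lambda}$ functions that vanish outside $U$ and satisfy $\int|g|\le C$ and $\sup|g|\le e^{C\lambda}$. For $I\subset[0,T]$, define the vector
$$Y(I)=\Big(\int_I\{g(X_t)-\Pi(g)\}\,dt\Big)_{g\in\mathcal H}.$$

**Lemma 5.3.** *(i) If $I$ is an interval of length at most $\ell$, where $\ell\ge1$, then $|Y(I)|_\infty$ has $L^{2\lambda}$ norm at most $C\ell\lambda^2$.*

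*(ii) If $I$ is a union of $n$ intervals of length at most $\lambda^2$, at mutual distance at least $\lambda^2$, then $\mathbb E|Y(I)|_\infty\le C\sqrt n\,\lambda^{9/2}$. In particular, $\mathbb E|Y([0,T])|_\infty\le C\sqrt T\lambda^{7/2}$.*

*Proof.* Lemma 5.1 gives
$$\sup_x\mathbb E_x\int_0^1|g(X_t)|dt\le\int_0^1\min(e^{C\lambda},C/t)\,dt\le C\lambda .$$
By the Markov property, the $k$th moment of this time integral is at most $k!(C\lambda)^k$. A maximum over $e^{C\lambda}$ variables costs only a constant factor in $L^k$ when $k\ge\lambda$. This proves (i).

By (c), the absolute regularity coefficients are at most $Ce^{-\kappa t}$. The coupling lemma of Berbee (1979) therefore replaces the separated blocks by independent copies, outside an event of probability $CTe^{-\kappa\lambda^2}$. This event is negligible because $T$ and all the variables involved are at most $e^{C\lambda}$. Now use the inequality
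$$\Big\|\sum_{i\le n}\xi_i\Big\|_k\le C\sqrt{kn}\,\max_i\|\xi_i\|_k \tag{5}$$
for independent centered variables, with $k=\lambda$. For the last assertion, split $[0,T]$ into odd and even blocks of length $\lambda^2$. ∎

From now on take $\mathcal H=\{K_h(\cdot-x)/s(x):x\in D_N\}$, with $\log N=O(\lambda)$. By Lemma 5.1, the lag-$t$ covariances $c_t$ of these functions satisfy $\int_0^\infty t|c_t|dt\le C$. Also, $s$ varies by $O(h^\nu)$ on each support. Hence, for an interval $I$ of length $\ell\ge1$,
$$\ell^{-1}\operatorname{Cov}(Y_x(I),Y_y(I))=\operatorname{Cov}(\varphi_h(x),\varphi_h(y))+O(\ell^{-1}+h^\nu\lambda). \tag{6}$$

**Lemma 5.4.** *If the first three derivatives of $\Upsilon$ are bounded, then, uniformly over models of size at most $R$,*
$$\mathbb E\Upsilon(\|S_T\|_D-m(h))-\mathbb E\Upsilon(\|\varphi_h\|_D-m(h))\to0 .$$

*Proof.* We use alternating long and short blocks, as Liu and Wu (2010) and Cui, Yang and Zhou (2019) do for kernel statistics of time series. The blocks are then compared through a smooth maximum, as in Chernozhukov, Chetverikov and Kato (2013).

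We have $|S_T(x)-S_T(y)|\le C\sqrt Th^{-3}|x-y|^\nu$. By this bound and Lemma 5.2, we may replace $D$ by $D_N$, where $N=\lceil e^{C_0\lambda}\rceil$ and $C_0$ is large.

Divide $[0,T]$ into $n=\lfloor T/(\lambda^{10}+\lambda^2)\rfloor$ pairs of blocks, of lengths $\lambda^{10}$ and $\lambda^2$, and a remainder. By Lemma 5.3, the short blocks and the remainder contribute $O(\lambda^{-1/2}+\lambda^{12}T^{-1/2})$ to $S_T$ in expected maximum norm. Couple the long blocks with independent copies.

Replace $|y|_\infty$ by
$$\gamma^{-1}\log\sum_x(e^{\gamma y_x}+e^{-\gamma y_x}),\qquad\gamma=\lambda^2,$$
at a cost of $O(1/\lambda)$. After composition with $\Upsilon$, the absolute second partial derivatives sum to $O(\gamma)$, and the third ones to $O(\gamma^2)$.

Now replace the long blocks, one at a time, by Gaussian vectors with the same covariance. By Taylor's formula and Lemma 5.3(i), the total error is at most
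$$C\gamma^2nT^{-3/2}(\lambda^{12})^3\le C\lambda^{30}T^{-1/2}\to0 .$$
By (6), the resulting covariance matrix differs entrywise from that of $\varphi_h$ by $O(\lambda^{-7})$. Gaussian interpolation bounds the remaining error by $C\gamma\lambda^{-7}\to0$. ∎

#### 5.1.4. Two lemmas on Gaussian fields

For real random variables $M$ and $M'$, let $d(M,M')$ be the supremum of $|\mathbb E\Upsilon(M)-\mathbb E\Upsilon(M')|$ over nondecreasing 1-Lipschitz functions $\Upsilon:\mathbb R\to[0,1]$. This is a complete metric for weak convergence, and it is at most the Kolmogorov distance. The next lemma is a quantitative, two-sided form of a comparison argument of Ding, Roy and Zeitouni (2017).

**Lemma 5.5.** *Let $\varphi$ be $A$-logarithmic and let $S\subset D_N$. Let $\chi$ be a centered Gaussian field on $S$ whose covariance differs entrywise from that of $\varphi$ by at most $\eta\le1/8$. Put $M=\max_S|\varphi|-m(1/N)$ and $M'=\max_S|\chi|-m(1/N)$. Then*
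$$d(M,M')\le C_A\sqrt\eta+\mathbb E\min(1,3\sqrt\eta\,|M|).$$

*Proof.* Let $\bar\varphi$ and $\bar\chi$ be the vectors $\pm\varphi(v)-m(1/N)$ and $\pm\chi(v)-m(1/N)$, indexed by $S\times\{\pm\}$. Let $(Y,Y')$ be this pair in either order. Put $t=\sqrt{2\eta}$ and
$$\alpha_i^2=\operatorname{Var}Y_i'+\eta-\operatorname{Var}Y_i\in[0,t^2].$$
Let $\xi_0$ and the $\xi_i$ be independent standard normal variables. Slepian's lemma and convexity give
$$\max_iY_i'+\sqrt\eta\,\xi_0\ \le_{\rm st}\ \max_i(Y_i+\alpha_i\xi_i)\ \le\ (1-t)\max_iY_i+t\max_i(Y_i+|\xi_i|). \tag{7}$$

The positive part of the last maximum has expectation at most $2\mathbb E\{\max_i(Y_i+\xi_i)\}_+$. For $Y=\bar\varphi$, this is at most $C_A$ by (F1), because a logarithmic field remains logarithmic after independent noise of bounded variance is added. For $Y=\bar\chi$, first use the Slepian inequality in (7) to compare $\bar\chi+\xi$ with $\bar\varphi+\xi$, and then apply (F1).

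Thus every nondecreasing 1-Lipschitz $\Upsilon$ satisfies $\mathbb E\Upsilon(M')\le\mathbb E\Upsilon((1-t)M)+C_At$. The same holds with $M$ and $M'$ exchanged. Applying the exchanged inequality to $(1-t)\Upsilon(\cdot/(1-t))$ gives $\mathbb E\Upsilon(M/(1-t))\le\mathbb E\Upsilon(M')+2C_At$. The lemma follows from these two bounds. ∎

Put $\bar K=K*K(-\cdot)$ and $\bar K_h=h^{-2}\bar K(\cdot/h)$.

**Lemma 5.6.** *Let $\ell(w)=-\log|a_0^{-1/2}w|+e(w)$, with $a_0$ positive definite and $e$ continuous. Let $\psi_h$ be a stationary centered Gaussian field with covariance $\bar K_h*\ell$. Let $Q_n$ be the $n\times n$ grid in a square $Q$, and let $u$ be continuous on the closure of $Q$. If $n\to\infty$ and $nh\to c_*\in(0,\infty)$, then $\max_{Q_n}(\psi_h+u)-m(h)$ converges to a law in $\mathcal G$.*

*Proof.* Rescale so that $Q_n=D_n$, and set
$$\tilde\psi(v)=\Big(1+\frac{u(v)}{2\log n}\Big)\psi_h(v).$$
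Both $\psi_h$ and $\tilde\psi$ are logarithmic, with a constant independent of $n$. The covariance of $\tilde\psi$ converges to $\ell(v-w)$ off the diagonal. Near the diagonal it has the form in (F3), with
$$g(k)=e(0)-\int\bar K(y)\log|a_0^{-1/2}(k-c_*y)|\,dy .$$
Hence $\max\tilde\psi-m(1/n)$ converges to a law in $\mathcal G$. Interleaving two bandwidth sequences shows that the limit depends on the sequence only through $c_*$.

By (F1), $\psi_h(v)/(2\log n)\to1$ in probability at the maximizers of both $\tilde\psi$ and $\psi_h+u$. The two maxima therefore differ by $o_{\mathbb P}(1)$. Finally, $m(h)-m(1/n)$ converges. ∎

#### 5.1.5. Convergence to a randomly shifted Gumbel law

Put $M_h=\|\varphi_h\|_D-m(h)$. By (F1), this family is tight. Fix $\varepsilon>0$. We choose parameters $L$, $k$, $J$ and $r$, in that order, and then let $h\to0$.

*Step 1: a grid with gaps.* Take $N=Jk\lceil L/(Jkh)\rceil$, so that $Nh\to L$. By Lemma 5.2, a large $L$ makes the expected discretization error at most $\varepsilon$. On $D_N$, the field $\varphi_h$ is $A_L$-logarithmic for small $h$.

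Divide $[0,1)^2$ into $J^2$ half-open squares $Q_j$ of side $1/J$, with lower left corners $x_j$. Let $S_j$ consist of the grid points in the lower left subsquare of $Q_j$ of side $(1-1/k)/J$, and let $S=\bigcup_jS_j$. The omitted points form a fraction at most $2/k$ of the grid. By (F1) and (F2), the probability that $|\varphi_h|$ attains its grid maximum outside $S$ is at most
$$C_L(e^{-c_Ly}+k^{-1/2}e^{2y})\qquad\text{for every }y>0 .$$
Choose $y$ and $k$ to make this at most $\varepsilon$. The choice does not depend on $J$.

*Step 2: coarse and fine fields.* Let $\rho$ be a smooth even probability density supported in $B_1$, and let $r\le1/J$. The coarse field is $\Psi(x)=\Phi(\rho_r(\cdot-x))$. It is continuous and does not depend on $h$. Put
$$\gamma_j(w)=-\log|a(x_j)^{-1/2}w|,\qquad\ell_j=\gamma_j-\rho_r*\rho_r*\gamma_j .$$
The Fourier transform of $\ell_j$ is a positive multiple of $\{1-\hat\rho(r\xi)^2\}/(\xi^\top a(x_j)\xi)\ge0$. So there are stationary centered Gaussian fields $\psi_j$ with covariances $\bar K_h*\ell_j$. Take them independent of each other and of $\Phi$, and define $\chi=\Psi+\psi_j$ on $Q_j$.

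By (4), for $x$ and $y$ within $3/J$ of $x_j$,
$$\Gamma(x,y)=\gamma_j(x-y)+\Gamma_0(x_j,x_j)+O(\omega_J),\qquad\omega_J\to0 .$$
Also, $\bar K_h*\rho_r*\rho_r*\gamma_j\to\rho_r*\rho_r*\gamma_j$ locally uniformly as $h\to0$. Therefore the covariances of $\chi$ and $\varphi_h$ differ by $O(\omega_J)+o(1)$ on $Q_j\times Q_j$.

Points in different sets $S_j$ are at least $1/(Jk)$ apart. For such pairs, the covariance of $\varphi_h$ tends uniformly to $\Gamma$ as $h\to0$, and so does that of $\chi$ as $r\to0$.

Let $M_h'=\max_S|\chi|-m(h)$. Step 1 and Lemma 5.5 show that, for large $J$ and then small $r$,
$$\limsup_{h\to0}d(M_h,M_h')\le3\varepsilon. \tag{8}$$

*Step 3: separating the two signs.* Let $\psi_j'$ be independent copies of the $\psi_j$, and put
$$M_h''=\max_j\max_{S_j}\max(\Psi+\psi_j,\,-\Psi+\psi_j')-m(h).$$
Let $E_j^+$, $E_j^-$ and $E_j'$ be the events that $\Psi+\psi_j$, $-\Psi-\psi_j$ and $-\Psi+\psi_j'$, respectively, exceed $m(h)+z$ somewhere on $S_j$. Given $\Psi$, different squares are independent, and $E_j^-$ and $E_j'$ have the same probability. Consequently,
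$$|\mathbb P(M_h'\le z)-\mathbb P(M_h''\le z)|\le\sum_j\big\{\mathbb P(E_j^+\cap E_j^-)+\mathbb P(E_j^+\cap E_j')\big\}. \tag{9}$$

Put $Y_j=\Phi(\rho_{1/J}(\cdot-x_j))$. Its variance is $\log J+O(1)$, and so is its covariance with $\chi(v)$ for $v\in Q_j$. Hence $\chi-Y_j$, on the rescaled grid $D_N\cap Q_j$, is logarithmic with a constant that depends on $L$ but not on $J$ or $r$.

On either intersection in (9), two maxima of fields with this law have a sum greater than $2\{m(h)+z\}$, because $Y_j$ cancels in the sum. If $z\ge z_J:=-\frac12\log J$, one of these maxima therefore exceeds $m(J/N)+\frac32\log J-C_L$. By (F2), each intersection has probability at most $C_LJ^{-3}\log J$. Thus (9) is at most $C_LJ^{-1}\log J$ for all $z\ge z_J$.

For $z<z_J$, both distribution functions are bounded by their values at $z_J$. These values are at most
$$\mathbb P(M_h\le z_J+1)+d(M_h,M_h')+C_LJ^{-1}\log J .$$
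Together with (8) and tightness, this gives $\limsup_hd(M_h,M_h'')\le7\varepsilon$ when $J$ is large.

*Step 4: the limit.* Given $\Psi$, the variable $M_h''$ is the maximum of $2J^2$ independent variables. Lemma 5.6 applies to each of them, with $u=\pm\Psi$. By dominated convergence and the closure properties of $\mathcal G$, the law of $M_h''$ converges to some $F_\varepsilon\in\mathcal G$.

Since $\varepsilon$ is arbitrary, the laws of $M_h$ are Cauchy in $d$ as $h\to0$. Their limit $F$ is also the limit of $F_\varepsilon$, so $F\in\mathcal G$. Lemma 5.4 transfers the convergence to $S_T$. Finally, the lower bound in (F2) gives
$$cze^{-2z}\le1-F(z)\le e^{-2z}\,\mathbb EZ$$
for large $z$. Hence $\mathbb EZ=\infty$. ∎

### 5.2. Proof of Theorem 3.3

Put $r_T=\beta^{-1}\log T-\frac34\log\log T$. For $h=T^{-1/(2\beta)}$, the bias of $\hat f$ is $O(T^{-1/2})$ and $m(h)=r_T+O(1)$. The upper bound follows from (F1) and Lemma 5.4 with $\Upsilon(x)=x$.

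For the lower bound, we construct a finite-dimensional submodel, dominate it by a Gaussian sequence experiment, and bound the Bayes risk there.

#### 5.2.1. A wavelet submodel

Let $\psi_\iota(x)=2^j\psi^e(2^jx-k)$, where $\iota=(j,k,e)$, be the orthonormal Meyer basis of $L^2(\mathbb R^2)$ (Meyer, 1992). The three functions $\psi^e$ are real Schwartz functions with Fourier support in an annulus $c_1\le|\xi|\le c_2$. Define
$$u_\iota=\sqrt{2\pi}\,(-\Delta)^{-1/2}\psi_\iota .$$
Then $u_\iota(x)=u^e(2^jx-k)$ for Schwartz functions $u^e$, and $\int\nabla u_\iota\cdot\nabla u_{\iota'}=2\pi\delta_{\iota\iota'}$.

Choose $J$ with $2^J\le T^{1/(2\beta)}<2^{J+1}$. Let $\mathcal I=\{\iota:0\le j\le J,\ |2^{-j}k|\le3\}$. We claim that, for $x,y\in D$,
$$\sum_{\iota\in\mathcal I}u_\iota(x)u_\iota(y)=-\log(|x-y|\vee2^{-J})+O(1). \tag{10}$$
By rapid decay, dropping the restriction on $k$ changes the sum by $O(1)$. The sum then equals $\langle Pv_x,Pv_y\rangle$, where $P$ projects onto levels $0,\dots,J$ and
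$$\hat v_x(\xi)=\sqrt{2\pi}\,e^{-i\xi\cdot x}|\xi|^{-1}\mathbf 1\{c_1\le|\xi|\le c_22^J\}.$$
The part of $v_x$ with frequencies in $[c_2,c_12^J]$ is fixed by $P$, and the rest has bounded norm. So the sum is $\langle v_x,v_y\rangle+O(1)$. In terms of the Bessel function $J_0$, this inner product is $\int_{c_1}^{c_22^J}J_0(t|x-y|)\,dt/t$, which gives (10).

Put $w_\theta=\sum_{\mathcal I}\theta_\iota u_\iota$. Rapid decay and the Cauchy–Schwarz inequality give
$$\sup_{x\notin U}|\nabla w_\theta(x)|^2\le C\sum_{\mathcal I}2^{-j}\theta_\iota^2 . \tag{11}$$

Fix a smooth positive density $f_0$ that equals a constant $c_0$ on $U$ and is proportional to $e^{-|x|}$ outside $B_5$. Set
$$A_j=\{1+\min(j,J-j)\}^2,\qquad\Theta=\prod_{\iota\in\mathcal I}[-A_j,A_j],\qquad\tau=\Big(\frac2{\pi c_0T}\Big)^{1/2}.$$
Consider the models with $\sigma$ equal to the identity, invariant density $f_\theta\propto f_0e^{\tau w_\theta}$, and drift $b_\theta=\frac12\nabla\log f_\theta$. Uniformly on $\Theta$,
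$$\|w_\theta\|_\infty\le CJ^3,\qquad\|\tau w_\theta\|_{C^\beta}\le C\tau\sum_jA_j2^{j\beta}\le C,\qquad\|\tau\nabla w_\theta\|_\infty\le C\tau2^J\to0 .$$

The drifts are therefore uniformly bounded and Hölder continuous, and $b_\theta(x)\cdot x\le-|x|/4$ outside $B_5$. For small $c$, the function $\exp(c\sqrt{1+|x|^2})$ is a common Lyapunov function. Boundedness of the drifts gives a common minorization on compact sets. Harris' theorem, in the quantitative form of Hairer and Mattingly (2011), yields (c) with uniform constants. Thus, for large $T$, all these models lie in $\mathcal P(\beta,R_0)$ for some $R_0=R_0(\beta)$.

Since $f_0$ is a Schwartz function, $\int u_\iota f_0=O(2^{-10j})$, and hence $|\int w_\theta f_0|\le C$. With $s_0^2=2c_0/\pi$, we obtain on $D$
$$\sqrt T(f_\theta-c_0)/s_0=w_\theta+O(1),\qquad s_\theta/s_0=1+O(\tau J^3).$$
It therefore suffices to show that every estimator $\tilde w$ satisfies
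$$\sup_{\theta\in\Theta}\mathbb E_\theta\|\tilde w-w_\theta\|_D\ge r_T-C. \tag{12}$$
We may truncate $\tilde w$ at $\pm CJ^3$. Events of probability $O(T^{-1/3})$ are then negligible. In particular, we may start all the processes from $f_0$, since this changes their laws by $O(\tau J^3)$ in total variation.

#### 5.2.2. Reduction to a Gaussian sequence

By Girsanov's theorem, the likelihood ratio up to time $t$, relative to $\theta=0$, has the form $\exp(\theta^\top\Delta_t-\frac12\theta^\top I_t\theta)$. Here $\Delta_t$ and $I_t$ are functions of the path, and
$$\eta^\top I_t\eta=\frac1{2\pi c_0T}\int_0^t|\nabla w_\eta(X_r)|^2dr,\qquad\eta\in\mathbb R^{\mathcal I}.$$
Let $\Lambda$ be the diagonal matrix with entries $1+\varepsilon_j$, where $\varepsilon_j=C_1(J^{-1}+2^{-j})$. We claim that, for large $C_1$ and uniformly on $\Theta$,
$$\mathbb P_\theta(\Lambda-I_T\text{ is positive definite})\ge1-CT^{-1/3}. \tag{13}$$

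It is enough to prove this for the stationary process. Let $\mu_T=T^{-1}\int_0^T\delta_{X_t}dt$, and let $\varrho$ be the restriction of $\mu_T-\Pi_\theta$ to $U$. Choose an even Schwartz function $g$ with $\hat g=1$ on $\{|\xi|\le2c_2\}$, and put $g_J=4^Jg(2^J\cdot)$. Convolution with $g_J$ fixes $|\nabla w_\eta|^2$. Hence
$$\Big|\int|\nabla w_\eta|^2d\varrho\Big|\le2\pi|\eta|^2\,\|g_J*\varrho\|_\infty .$$
Apply Lemma 5.3, with $\lambda=\log T$, to the functions $\mathbf 1_U\,g_J(\cdot-x)$, where $x$ ranges over a net of $B_5$ with sufficiently small polynomial mesh. Outside $B_5$, use the decay of $g$. This gives $\mathbb E_\theta\|g_J*\varrho\|_\infty\le CJ^{7/2}T^{-1/2}$. The norm is thus at most $1/J$ with the required probability. Moreover,
$$\int_U|\nabla w_\eta|^2d\Pi_\theta\le2\pi c_0(1+C\tau J^3)|\eta|^2 .$$
Together with (11), these bounds prove (13).

We now stop the observation and supply the missing information; compare the time-change arguments of Delattre and Hoffmann (2002). Let $T'$ be the minimum of $T$ and the first time at which $\Lambda-I_t$ is not positive definite. The matrix $I_t$ is continuous and nondecreasing, so $I_{T'}\le\Lambda$. By (13), we may assume that $\tilde w$ uses only the path up to $T'$.

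Given that path, let the statistician also observe
$$Y'\sim N\big((\Lambda-I_{T'})\theta,\ \Lambda-I_{T'}\big).$$
With $Y=\Delta_{T'}+Y'$, the joint likelihood ratio is $\exp(\theta^\top Y-\frac12\theta^\top\Lambda\theta)$ for every $\theta\in\mathbb R^{\mathcal I}$. Therefore $Y$ is sufficient. Since each of these ratios has mean one, $Y\sim N(\Lambda\theta,\Lambda)$ under $\theta$. The loss is convex, so it remains to prove (12) for estimators based on
$$y_\iota=\theta_\iota+\xi_\iota,\qquad\xi_\iota\sim N\big(0,(1+\varepsilon_j)^{-1}\big)\ \text{independent}.$$

#### 5.2.3. The Bayes risk

Let $\theta$ be uniform on $\Theta$. Call $\iota$ *good* if $|\theta_\iota+2\xi_\iota|\le A_j$. On this event, the density of $(y_\iota,\xi_\iota)$ is proportional to
$$e^{-(1+\varepsilon_j)\xi_\iota^2/2}\,\mathbf 1\{|y_\iota-\xi_\iota|\le A_j,\ |y_\iota+\xi_\iota|\le A_j\},$$
which is even in $\xi_\iota$.

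Condition on $y$, on the set of good indices, and on the noise at the other indices. Then $\tilde w-w_\theta$ is a known function plus the symmetric field $\Xi'=\sum_{\rm good}\xi_\iota u_\iota$. By the triangle inequality, the Bayes risk is at least $\mathbb E\|\Xi'\|_D$.

Let $\Xi=\sum_{\mathcal I}\xi_\iota u_\iota$. By (10) and $\sum_j\varepsilon_j\le C$, this field is logarithmic on $D_{2^J}$. Let $v^*$ be its maximizer on that grid. Given $\xi$, the index $\iota$ fails to be good with probability at most $|\xi_\iota|/A_j$. Therefore
$$\mathbb E\|\Xi'\|_D\ge\mathbb E\,\Xi'(v^*)\ge\mathbb E\max\Xi-\sum_{j=0}^J\frac1{A_j}\,\mathbb E\sum_{k,e}\xi_{j,k,e}^2\,|u_{j,k,e}(v^*)| . \tag{14}$$

It remains to bound the coefficients near the random point $v^*$. Fix $j$, $e$ and $l\in\mathbb Z^2$. Put $\zeta(v)=\xi_{j,\lfloor2^jv\rfloor+l,e}$, with the value zero if this index is outside $\mathcal I$. The covariances of $\zeta$ with itself and with $\Xi$ are bounded. So $\Xi+\zeta$ and $\Xi-\zeta$ are logarithmic, uniformly in $j$, $e$ and $l$. We have
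$$|\zeta(v^*)|\le\max\{\max(\Xi+\zeta),\max(\Xi-\zeta)\}-\max\Xi ,$$
and (F1) gives $\mathbb E\zeta(v^*)^2\le C$.

The corresponding factor $|u_{j,k,e}(v^*)|$ is at most $C(1+|l|)^{-3}$. Each expectation in the last term of (14) is thus bounded. Since $\sum_jA_j^{-1}\le C$, another application of (F1) shows that the Bayes risk is at least $m(2^{-J})-C=r_T-O(1)$. This proves (12). ∎

## 6. Remaining Proofs

### 6.1. Proof of Corollary 3.2

Apply Lemma 5.3 to $K_h(\cdot-x)$ and to the entries of $K_h(\cdot-x)a(\cdot)$, with $x$ in the grid used in Lemma 5.4. Since $d\langle X\rangle_t=a(X_t)dt$, we get
$$\|\hat f-f\|_D+\|\hat A-fa\|_D=O_{\mathbb P}(\lambda^{7/2}T^{-1/2}+h^\nu).$$
In the plane, $\sqrt{\det(fa)}=f\sqrt{\det a}$. Hence
$$\|\hat s/s-1\|_D=o_{\mathbb P}(\lambda^{-3}). \tag{15}$$
Also, $\|S_T\|_D=O_{\mathbb P}(\lambda)$, and $\sqrt T\|\mathbb E\hat f-f\|_D=O(\sqrt Th^\beta)\to0$. The corollary follows from Theorem 3.1. ∎

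### 6.2. Proof of Proposition 4.1

Let $\ell=T/n$. The conditional covariance of $\hat sS^*/s$ at $(x,y)$ is
$$\frac1T\sum_{i=1}^nY_x(I_i)Y_y(I_i)-\frac{S_T(x)S_T(y)}n .$$
The second term is $O_{\mathbb P}(\lambda^2/n)$ uniformly.

By Lemma 5.3(i), each product in the first term has $L^\lambda$ norm at most $C\ell^2\lambda^4$. Treat odd and even blocks separately, couple each family with independent copies, and apply (5). The largest deviation of the first term from its mean is
$$O_{\mathbb P}\big(T^{-1}\sqrt{\lambda n}\,\ell^2\lambda^4\big)=O_{\mathbb P}(\lambda^{9/2}T^{-1/8})=o_{\mathbb P}(\lambda^{-2}).$$
By (6) and (15), the conditional covariance of $S^*$ therefore differs entrywise from that of $\varphi_h$ by $o_{\mathbb P}(\lambda^{-2})$.

Use the Gaussian interpolation from Lemma 5.4, again with $\gamma=\lambda^2$, and then Lemma 5.2. The conditional law of $\max_{D_N}|S^*|-m(h)$ converges in probability to $F$. Since $F$ is continuous and strictly increasing, the quantiles converge as well. Corollary 3.2 then gives the coverage probability. ∎
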